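# Branch points of least-area disks at corners: the critical angle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study solutions of the classical Plateau problem in $\mathbb R^3$ at a corner of the boundary curve. Let $\alpha_0=75.96\ldots^\circ$ be $\pi$ times the root in $(0,1)$ of $3a^3-11a^2-3a+3$. We prove that a least-area disk is never branched at a point where two $C^3$ arcs meet at an angle $\alpha>\alpha_0$. The threshold is optimal. For every $\alpha\le\alpha_0$ we construct a polygon whose unique least-area disk turns through the angle $2\pi+\alpha$ around a vertex of angle $\alpha$. No other branching can occur at a corner. Thus boundary branch points, which are absent for smooth contours, do exist for piecewise smooth ones.

## 1. Introduction

Let $\Gamma\subset\mathbb R^3$ be a rectifiable Jordan curve. Let $\mathcal C(\Gamma)$ be the class of continuous $W^{1,2}$ maps of the closed disk whose boundary values parametrize $\Gamma$ monotonically. A *least-area disk*, or Douglas–Radó solution, is a minimizer of the Dirichlet energy in $\mathcal C(\Gamma)$. This paper asks whether such a disk can have a branch point when $\Gamma$ is piecewise smooth, for instance a polygon.

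Interior branch points were excluded by Osserman [12], Gulliver [8] and Alt [1]. Along real analytic boundary arcs they were excluded by Gulliver and Lesley [9], and in every codimension by White [13]. The case of smooth contours stayed open until the recent work of Gao [7], which covers curves with Hölder continuous tangent; see also Guo [10]. Gao also shows that the differential can vanish on a contour which is merely $C^1$. His example is planar, so it does not overlap itself.

None of these results applies at a corner. The behaviour of minimal surfaces there was described by Beeson [2] and, for $C^{2,\mu}$ arcs, by Dziuk [6]; see [5, Chapter 3]. We recall the statement.

Say that $\Gamma$ has a *corner of angle* $\alpha\in(0,\pi)$ at a point if near that point it consists of two regular $C^3$ arcs whose tangent rays form the angle $\alpha$. Parametrize a minimal disk $X$ near the corner by an upper half-disk, with the corner at $z=0$. After an isometry of $\mathbb R^3=\mathbb C\times\mathbb R$ we have $X=(w,u)$ and $X(0)=0$, and for some $c,\delta,m>0$
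$$
w_z=z^{m-1}(c+o(1)),\qquad |w_{\bar z}|+|u_z|=O(|z|^{m-1+\delta}),\qquad m\pi\equiv\pm\alpha \pmod{2\pi}. \tag{1.1}
$$

**Definition 1.1.** The number $\omega=m\pi$ is the ***total angle*** of $X$ at the corner. The corner is a ***branch point*** if $\omega>2\pi$.

The unbranched values $\alpha$ and $2\pi-\alpha$ both occur for plane polygons. The expansion (1.1) does not tell which of the remaining values a minimizer can take. Work on polygonal contours often avoids the issue through a convexity assumption, as in [11]. To our knowledge it was not known whether any of these values occurs.

We give a complete answer. The polynomial
$$
q(a)=3a^3-11a^2-3a+3
$$
is decreasing on $[0,1]$ and has exactly one root there, $a_0=0.42204\ldots$. We set $\alpha_0=\pi a_0$.

**Theorem 1.2.** *Assume that a least-area disk in $\mathbb R^3$ has a branch point at a corner of angle $\alpha$. Then $\alpha\le\alpha_0$ and $\omega=2\pi+\alpha$.*

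The analogy with smooth contours might suggest that the remaining case is empty too. Our second theorem shows that all of it occurs, including the critical angle.

**Theorem 1.3.** *For every $\alpha\in(0,\alpha_0]$ there is a simple closed polygon in $\mathbb R^3$, with a vertex of angle $\alpha$, which bounds exactly one least-area disk up to reparametrization. This disk is injective, and its total angle at that vertex is $2\pi+\alpha$.*

Combining Theorem 1.2 with [1, 8, 9, 12] gives the following statement. It applies, for example, to every polygon in the cubic lattice.

**Corollary 1.4.** *If all the angles of a simple closed polygon in $\mathbb R^3$ exceed $\alpha_0$, then its least-area disks have no branch points in the interior, on the edges or at the vertices.*

We do not treat cusps or arcs less regular than $C^3$. In Theorem 1.3 minimality is meant among disks.

## 2. Outline of the proof

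Near a branched corner the surface is a graph over a sector of opening $\omega>2\pi$. It therefore has two sheets over a sector of opening $\omega-2\pi$. We use two kinds of competitors.

The first kind (Section 5) cuts both sheets along an arc issuing from the corner and reglues them crosswise. This is Osserman's construction [12], adapted to the boundary in [9, 13]. It shows that the leading homogeneous part of the difference of the sheets cannot vanish on a ray. The same principle restricts the homogeneity of boundary blow-ups of minimizing currents in [3]. We must also exclude contact of high, possibly infinite, order between the sheets. This is the difficulty overcome at smooth points in [7]. Proposition 5.3 gives a self-contained argument in sectors.

When $\alpha>2\pi/5$, only one leading term survives these tests, namely $r^{4/m}\sin(4\theta/m)$. The second kind of competitor moves the branch point away from the corner through a family of Schwarz–Christoffel maps. In Section 4 we compute the resulting change of energy exactly, and this is where $q$ appears. Theorem 1.2 follows in Section 6.

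For Theorem 1.3 we inscribe polygons in a very flat copy of the surviving model. In Section 7 the energy formula shows that their least-area disks converge to the model. A zero of $w_z$ could still lie close to the vertex without reaching it. Section 8 excludes this by comparison with a symmetric minimal disk.

## 3. Preliminaries and reduction to a graph

We use the following classical facts; see [4] for (a), (c) and (d).

- **(a)** Least-area disks exist. They are harmonic, weakly conformal and injective on the boundary, and they minimize area in $\mathcal C(\Gamma)$. Conversely, a weakly conformal minimizer of area is a least-area disk.
- **(b)** A least-area disk in $\mathbb R^3$ has no interior branch points, true or false [1, 8, 12].
- **(c)** A minimal surface extends across a straight boundary segment by Schwarz reflection.
- **(d)** (Radó's lemma.) If a nonconstant harmonic function on a disk, continuous up to the boundary, vanishes with its gradient at an interior point, then it changes sign at least four times on the boundary.

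**Assumption 3.1.** $X$ is a least-area disk with a corner at the origin, normalized as in (1.1), and $\omega=m\pi>2\pi$.

By (1.1), $w^{1/m}$ is $C^1$ with invertible differential at $0$. So near the corner $X$ is the graph of a solution of the minimal surface equation over a curvilinear sector in the Riemann surface of the logarithm.

We straighten this sector. Let $\Gamma_0,\Gamma_1$ be arclength parametrizations of the two arcs, extended in a $C^3$ way past the origin. For $\zeta=s+te^{i\omega}$ with $s,t$ real, set
$$
\Psi(\zeta,\tau)=\Gamma_0(s)+\Gamma_1(t)+(0,\tau)=:(\Phi(\zeta),\tau+\beta(\zeta)).
$$
Then $D\Phi(0)=\mathrm{Id}$ and $\nabla\beta(0)=0$. Write $\zeta=re^{i\theta}$. Near the corner, $X$ is the image under $\Psi$ of the graph of a function $V$ on
$$
\Sigma=\{0<r<r_0,\ 0<\theta<\omega\}.
$$
The function $V$ vanishes on the two sides of $\Sigma$, and $|\nabla V|=O(r^{\lambda-1})$ for some $\lambda>1$.

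On $\Sigma'=\{0<r<r_0,\ 0<\theta<\omega-2\pi\}$ we define
$$
v(r,\theta)=\tfrac12\big(V(r,\theta+2\pi)-V(r,\theta)\big).
$$
The function $2v\circ\Phi^{-1}$ is a difference of two minimal graphs. It is therefore real analytic, and
$$
\operatorname{div}(A\nabla v)=0,\qquad A\to\mathrm{Id}\ \text{ as } r\to0. \tag{3.1}
$$

When $2<m<3$ we have $\omega=2\pi+\alpha$. In this case we fix a solution $V_0$ of $\Delta V_0=-\Delta\beta(0)$ which vanishes on the sides of $\Sigma$.

- If $m\ne5/2$, we take a multiple of the polynomial $\operatorname{Im}\zeta\cdot\operatorname{Im}(e^{-i\omega}\zeta)$.
- If $m=5/2$, we take a multiple of $(\operatorname{Im}\zeta)^2+\frac2{5\pi}\operatorname{Im}(\zeta^2\log\zeta)$.

**Lemma 3.2.** *Let $2<m<3$ and assume $V=O(r^\lambda)$ with $1<\lambda<2$. If $1<\nu<\min\{3\lambda-2,\lambda+1\}$ and $m\nu\notin\mathbb Z$, then there are real numbers $v_j$ such that*
$$
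V=V_0+\sum_{3\le j<m\nu}v_j\operatorname{Im}\zeta^{j/m}+O(r^\nu).
$$
*The gradient of the remainder is $O(r^{\nu-1})$.*

*Proof.* Put $W=V+\beta$. Schauder estimates on dyadic annular sectors give $|\nabla^kW|\le Cr^{\lambda-k}$ for $k\le2$. The minimal surface equation for $W\circ\Phi^{-1}$ gives
$$
|\Delta W|\le C(r+|\nabla W|^2)|\nabla^2W|+C|\nabla W|.
$$
Hence $\Delta(V-V_0)=O(r^{\nu-2})$.

Expand $V-V_0$ in the functions $\sin(j\theta/m)$ and solve the resulting Euler equations. Since $\nu\ne j/m$ for all $j$, this yields the expansion in the quadratic mean on each annulus. Local $W^{2,p}$ estimates give the pointwise bounds. The terms $j=1,2$ are absent because $V=O(r)$. ∎

## 4. The linear model

In this section $0<a<1$, $b=1+a$, $m=2+a$, and $\mathbb H$ is the upper half-plane. For $z_0=x+iy\in\overline{\mathbb H}$ we set
$$
N(z)=(z-z_0)(z-\bar z_0),\qquad M(z)=z^2-\frac{2m}{b}xz+\frac ma|z_0|^2,\qquad \zeta_{z_0}(z)=z^aM(z).
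$$
A direct computation gives
$$
\zeta_{z_0}'=mz^{a-1}N,\qquad M(z_0)=\frac{2}{ab}\,z_0\,(x-iby). \tag{4.1}
$$
So $\zeta_{z_0}$ maps the two real half-lines homeomorphically onto the rays $\mathbb R_+$ and $e^{i\pi a}\mathbb R_+$.

Near infinity, $Z=\zeta_{z_0}^{1/m}=z+O(1)$ is a holomorphic coordinate, real on the real axis. Thus $(\mathbb H,\zeta_{z_0})$ is a compactly supported modification of the flat sector of opening $m\pi$, in which the branch point has moved to $z_0$.

Let $\mathcal U(z_0)$ be the set of $u\in W^{1,2}_{\rm loc}(\overline{\mathbb H})$ which vanish on $\mathbb R$ and equal $\operatorname{Im}Z^4$ near infinity. Let $\mathbb H_T$ be the bounded part of $\mathbb H$ cut off by $\{|Z|=T\}$. For $u\in\mathcal U(z_0)$ the quantity
$$
\mathcal E(u)=\int_{\mathbb H_T}|\nabla u|^2-2\pi T^8
$$
does not depend on $T$ once $T$ is large. It vanishes for $z_0=0$ and $u=\operatorname{Im}z^4$.

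**Theorem 4.1.**

- *(i) If $a>a_0$, there is a smooth $u\in\mathcal U(1)$ with $\mathcal E(u)<0$.*
- *(ii) If $a\le a_0$, then $\mathcal E(u)\ge0$ for every $z_0$ and every $u\in\mathcal U(z_0)$. Equality holds only if $z_0=0$ and $u=\operatorname{Im}z^4$.*

### 4.1. The energy formula

Write
$$
Z^4=\sum_{k\ge0}c_kz^{4-k}=P+R,
$$
where $P$ is a polynomial and $R=O(1/z)$. By (4.1),
$$
zM\,(Z^4)'=4N\,Z^4. \tag{4.2}
$$

**Lemma 4.2.** *For every $u\in\mathcal U(z_0)$,*
$$
\mathcal E(u)=E(z_0)+\int_{\mathbb H}|\nabla(u-\operatorname{Im}P)|^2. \tag{4.3}
$$
*Here $E(0)=0$, and for $z_0\ne0$*
$$
E(z_0)=\frac{4\pi(2-a)^2}{a^3}\,|z_0|^8\,\Theta\Big(\frac{4a^2x^2}{b^2|z_0|^2}\Big),
$$
*where, with $\kappa=(3a+2)/(6a)$,*
$$
\Theta(s)=1-8s+(2+16\kappa)s^2-16\kappa^2s^3+\kappa^2(6\kappa-1)s^4 .
$$

*Proof.* Put $\varphi=u-\operatorname{Im}P$ and $u_*=\operatorname{Im}Z^4$. Near infinity $\varphi=\operatorname{Im}R$. Green's formula gives
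$$
\mathcal E(u)=\int_{\mathbb H_T}|\nabla\varphi|^2+\int_{\{|Z|=T\}\cap\mathbb H}\big(\varphi\,\partial_nu_*-u_*\partial_n\varphi-\varphi\,\partial_n\varphi\big).
$$
If $R=\sum_{k\ge1}\rho_kZ^{-k}$, the boundary integral tends to $-4\pi\rho_4$. So (4.3) holds with
$$
E(z_0)=-\pi\cdot\frac1{2\pi i}\oint R\,(Z^4)'\,dz,
$$
where the integral is taken over a large circle.

By (4.2) and the identity $P'=(Z^4)'-R'$,
$$
\frac{zMP'^2}{N}=4Z^4(Z^4)'-8Z^4R'+O(z^{-3}).
$$
We integrate this over the circle. The first term on the right is exact, and the second can be integrated by parts. The left side has poles only at $z_0$ and $\bar z_0$. For $y>0$ we obtain, using (4.1),
$$
E(z_0)=-\frac{\pi}{8y}\operatorname{Im}\big[z_0M(z_0)P'(z_0)^2\big]
=-\frac{\pi}{4aby}\operatorname{Im}\big[(z_0P'(z_0))^2(x-iby)\big]. \tag{4.4}
$$

The function $E$ is continuous and homogeneous of degree $8$, so we may assume $|z_0|=1$ and $y>0$. The binomial series gives $c_0=1$ and
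$$
c_1=-\frac{8x}{b},\qquad c_2=\frac4a+\frac{8(2-a)x^2}{b^2},\qquad c_3=-\frac{8(2-a)x}{ab}+\frac{32a(2-a)x^3}{3b^3}. \tag{4.5}
$$
Let $s=4a^2x^2/b^2$. Reducing by means of $z_0^2=2xz_0-1$, we find
$$
z_0P'(z_0)=\frac{4(2-a)}{a}(Lz_0-K),\qquad K=1-s,\qquad L=\frac{4ax}{b}(1-\kappa s).
$$
Since $2b/a=6\kappa-1$,
$$
\begin{aligned}
-\frac1{by}\operatorname{Im}\big[(Lz_0-K)^2(x-iby)\big]&=K^2-L^2+\frac{2ax}{b}(xL^2-LK)\\
&=(1-s)^2-4s(1-\kappa s)^2+(6\kappa-1)s^2(1-\kappa s)^2-2s(1-s)(1-\kappa s).
\end{aligned}
$$
The last expression is $\Theta(s)$. Inserting it in (4.4) completes the proof. ∎

### 4.2. Proof of Theorem 4.1

The argument of $\Theta$ ranges over $[0,s_1]$, where $s_1=4a^2/b^2$ corresponds to real $z_0$. Substitution gives
$$
\Theta(s_1)=\frac{(1-a)(3+27a+29a^2-3a^3)}{9b^7}\,q(a). \tag{4.6}
$$

If $a>a_0$, then $E(1)<0$. Take $u=\operatorname{Im}P+\chi(|Z|/T)\operatorname{Im}R$, where $\chi$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. The integral in (4.3) tends to $0$ as $T\to\infty$. This proves (i).

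Now let $a\le a_0$, so that $a<1/2$. We have
$$
\Theta'(s)=-4(1-\kappa s)B(s),\qquad B(s)=2-(6\kappa+1)s+\kappa(6\kappa-1)s^2 .
$$
Moreover,
$$
1-\kappa s_1=\frac{3+2a-3a^2}{3b^2}>0,\qquad B(s_1)=\frac{2q(a)}{3b^3}\ge0,\qquad B'(s_1)=\frac{8(3a+2)}{3b}-\frac{4a+2}{a}<0 .
$$
Since $B$ is convex, $B\ge0$ on $[0,s_1]$. So $\Theta$ is nonincreasing there, and (4.6) gives $E\ge0$.

If $\mathcal E(u)=0$, then $u=\operatorname{Im}P$ by (4.3), and hence $R\equiv0$. By (4.2), $P'/P=4N/(zM)$. If $z_0\neq0$, the right side has residue $4a/m\in(0,1)$ at the origin. This is impossible for the logarithmic derivative of a polynomial. ∎

### 4.3. Two technical lemmas

The next two lemmas are used only for Theorem 1.3.

**Lemma 4.3.** *For $z_0=1$, the numbers $P'(1)$ and $c_5$ do not both vanish.*

*Proof.* By (4.2), $zMP'-4NP=4NR-zMR'$. The left side is a polynomial and the right side is $5c_5z+O(1)$. So both equal $5c_5z+\text{const}$. If $P'(1)=0$, differentiating at $z=1$ gives $5c_5=M(1)P''(1)$. By (4.1) and (4.5),
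$$
M(1)=\frac2{ab}\neq0,\qquad P''(1)=\frac{4(2-a)(1-a)(1+3a)}{ab^2}\ne0. \qquad∎
$$

Let $S$ be the closed upper half of the unit disk.

**Lemma 4.4.** *Let $f:S\to\mathbb C$ be continuous and holomorphic inside. Assume $f=\tau^m$ on $\partial S$, where $\tau:\partial S\to\partial S$ is continuous, monotone of degree one, and fixes $0$ and $\pm1$. Glue $\{|Z|\ge1,\ \operatorname{Im}Z\ge0\}$ to $S$ by $Z=\tau$, and extend $f$ by $Z^m$. Then the glued surface can be identified with $\overline{\mathbb H}$, conformally on each piece, so that $f=\zeta_{z_0}$ for some $z_0\in\overline{\mathbb H}$.*

*Proof.* By reflection in lines and circles, $f$ extends holomorphically across $\partial S\setminus\{0\}$. In particular $\tau$ is a homeomorphism.

Near a point $p$ of the seam, $f-f(p)$ maps the two sides onto curvilinear sectors of finite opening which fit along their edges. Hence a suitable root of $f-f(p)$ is a local coordinate. Adding the point at infinity, with coordinate $-1/Z$, we obtain a compact bordered Riemann surface which is a disk. We uniformize it by $z\in\overline{\mathbb H}\cup\{\infty\}$, with the vertex at $0$ and $z=Z+O(1)$ at infinity.

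The function $z^{-a}f$ is real on $\mathbb R\setminus\{0\}$. It is $O(|z|^{-a})$ at $0$ and asymptotic to $z^2$ at infinity. So it is a real monic quadratic polynomial, and the same holds for $z^{1-a}f'/m$. The latter is nonnegative on $\mathbb R$, because $f$ is monotone along both rays. It therefore equals $(z-z_0)(z-\bar z_0)$ for some $z_0$. ∎

## 5. Cutting and regluing

Throughout this section Assumption 3.1 holds.

Our competitors are topological disks obtained from $X$ by replacing a neighbourhood of the corner with a continuous graph of finite Dirichlet integral over a branched plane domain. Use the horizontal projection as a holomorphic coordinate on the new part. After a quasiconformal reparametrization, such a disk belongs to $\mathcal C(\Gamma)$.

Let $\Omega$ be a Jordan domain with $0\in\partial\Omega$, piecewise smooth away from $0$. Assume that it lies in a closed subsector of $\Sigma'$ of opening less than $2\pi$. Let $\gamma\subset\Omega$ be a smooth simple arc from a point of $\Omega$ to $0$. A function $\tilde v$ on $\overline\Omega\setminus\gamma$ is a *twisted competitor* if:

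- it has finite Dirichlet integral and is continuous up to each side of $\gamma$;
- it takes opposite values on the two sides of $\gamma$;
- it equals $v$ on $\partial\Omega$ and tends to $0$ at the origin.

**Lemma 5.1.** *For every $\eta>0$ there is $\rho>0$ such that, if $\Omega\subset\{r<\rho\}$, every twisted competitor satisfies*
$$
\int_\Omega|\nabla\tilde v|^2\ge(1-\eta)\int_\Omega|\nabla v|^2 .
$$

*Proof.* Slit $\Sigma$ along $\gamma$ and along its copy at angle $\theta+2\pi$. Near the corner the slits separate three sectors. Glue the slits crosswise. This joins the two outer sectors and closes up the middle one. It amounts to folding a boundary arc of the slit disk onto itself, so the result is a disk with the original boundary.

The two sheets over $\Omega$ are $\bar V\mp v$, where $\bar V$ is their average. We replace them with $\bar V\mp\tilde v$, which is continuous on the new disk.

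The Hessian of $\mathcal A(\xi)=\sqrt{1+|\xi|^2}$ is at most the identity, with equality at $0$. Hence
$$
\mathcal A(\xi+\xi')+\mathcal A(\xi-\xi')-2\mathcal A(\xi)
$$
is always at most $|\xi'|^2$, and it is $(1-o(1))|\xi'|^2$ as $\xi,\xi'\to0$. We use the first bound for the new sheets and the second for the old ones, in the coordinate $\Phi(\zeta)$. The claim follows from the minimality of $X$ and $D\Phi=\mathrm{Id}+O(r)$. ∎

**Corollary 5.2.**

- *(i) The function $v$ does not vanish identically on any open set.*
- *(ii) Let $v_*=c\,r^\mu\sin(\mu(\theta-\theta_*))$ with $c\ne0$, $\mu>0$ and $0<\theta_*<\omega-2\pi$. Then it is impossible that $|v-v_*|+r|\nabla(v-v_*)|=o(r^\mu)$.*

*Proof.* (i) Otherwise $v\equiv0$ by analyticity. Then, near the corner, $X$ lies on a single-valued Lipschitz minimal graph over a punctured disk. This graph extends smoothly across the puncture.

Perform the regluing with $\tilde v=0$, and give the new part the conformal structure pulled back from the graph. We obtain a conformal harmonic disk spanning $\Gamma$, with the same area as $X$. It has an interior branch point at the tip of $\gamma$, which contradicts facts (a) and (b).

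(ii) Let $\Omega_1$ be a narrow sector of radius $1$ around the ray $\theta=\theta_*$, and let $\gamma_1$ be the part of this ray with $r\le1/2$. Let $\varphi\ge0$ be a bump function supported near the midpoint of $\gamma_1$.

The function $\tilde v_*=v_*+t\operatorname{sign}(v_*)\varphi$ takes opposite values on the two sides of $\gamma_1$. For small $t>0$,
$$
\int_{\Omega_1}\big(|\nabla\tilde v_*|^2-|\nabla v_*|^2\big)=-4t\int_{\gamma_1}\varphi|\nabla v_*|+O(t^2)<0 .
$$
Choose a bounded $\chi$ with $\chi=0$ on $\gamma_1$, $\chi=1$ on $\partial\Omega_1\setminus\{0\}$ and $|\nabla\chi|\le C/r$. Put $v_\rho=\rho^{-\mu}v(\rho\,\cdot)$. Then $\tilde v_*+\chi(v_\rho-v_*)$ is a rescaled twisted competitor, and it violates Lemma 5.1 as $\rho\to0$. ∎

### 5.1. A Hopf lemma without a sign condition

A positive harmonic function in a sector of opening $\vartheta$ cannot vanish at the vertex to order higher than $\pi/\vartheta$. Minimality forces the same conclusion for $v$, whatever its sign.

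**Proposition 5.3.** *Assume $v=O(r^\mu)$ on a closed subsector of $\Sigma'$ of opening $\vartheta<2\pi$. Then $\mu\vartheta\le\pi$.*

We deduce it from a statement about harmonic functions.

**Lemma 5.4.** *Let $\varphi\not\equiv0$ be harmonic in a neighbourhood of $\overline{\mathbb H}$. Assume that for some $k>1$*
$$
|\varphi|+(1+|\xi|)|\nabla\varphi|\le C(1+|\xi|)^{-k}.
$$
*Then there are $p\in\mathbb H$ and a function $\varphi_p$ on $\overline{\mathbb H}$ slit along $p+i\mathbb R_+$ with $\int|\nabla\varphi_p|^2<\int|\nabla\varphi|^2$. It is continuous up to the two sides of the slit and takes opposite values there. It equals $\varphi$ on $\mathbb R$ and tends to $0$ at infinity.*

*Proof.* **Step 1. The energy gap.** Let $p=x+iy$. The map $\big((\xi-p)/(\xi-\bar p)\big)^{1/2}$ sends the slit half-plane conformally onto a half-disk. The two sides of the slit go to opposite radii, and $t\in\mathbb R$ goes to $e^{i\theta(t)}$ with $\theta(t)=\arg(t-p)$.

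Transfer the boundary values of $\varphi$ to the semicircle and extend them to an antipodally odd function on the circle. Let $\varphi_p$ be the pullback of its harmonic extension.

We have
$$
\theta'(t)=\frac{y}{|t-p|^2},\qquad \sin(\theta(t)-\theta(s))=\frac{y(t-s)}{|t-p||s-p|}.
$$
Douglas' formula for the Dirichlet integral then gives
$$
\int|\nabla\varphi_p|^2=\frac1{2\pi}\iint\frac{\varphi(t)^2+\varphi(s)^2-2\varphi(t)\varphi(s)\cos(\theta(t)-\theta(s))}{(t-s)^2}\,dt\,ds .
$$
The same expression with the cosine replaced by $1$ equals $\int|\nabla\varphi|^2$. So the difference of the two energies is
$$
\mathcal G(p)=\frac1\pi\iint\varphi(t)\varphi(s)\,\frac{1-\cos(\theta(t)-\theta(s))}{(t-s)^2}\,dt\,ds .
$$

Since $\varphi(iy)=o(1/y)$, the Poisson formula gives $\int_{\mathbb R}\varphi=0$. For $p=iy$, the kernel above multiplied by $y^2$ lies in $[0,1/2]$ and tends to $1/2$ as $y\to\infty$. By dominated convergence,
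$$
y^2\mathcal G(iy)\to0. \tag{5.1}
$$

**Step 2. An equation for $\mathcal G$.** Let $J(p)=\int\varphi(t)|t-p|^{-1}dt$. It satisfies $\Delta J+J_y/y=0$. Differentiating under the integral sign, with $\partial_p\theta(t)=i/(2(t-p))$, we get
$$
\partial_p\mathcal G=-\frac{2iy}{\pi}(\partial_pJ)^2,\qquad\text{and then}\qquad \partial_{\bar p}\partial_p\mathcal G=\frac1\pi|\partial_pJ|^2 .
$$
Therefore
$$
\Delta\mathcal G=|\nabla\mathcal G|/y. \tag{5.2}
$$
The function $\mathcal G$ is not constant. Indeed $J$ is unbounded near any real point where $\varphi\neq0$.

**Step 3. Comparison.** Assume $\mathcal G\ge0$. Then $\mathcal G>0$ by the strong maximum principle.

In the hyperbolic metric, (5.2) reads $\Delta\mathcal G=|\nabla\mathcal G|$. Let $\varrho$ be the hyperbolic distance from $i$. The function $g=-\log(1-e^{-2\varrho})$ solves the same equation, since $g'=1-\coth\varrho$.

For small $c>0$ we have $\mathcal G\ge cg$ on $\{\varrho=1\}$, and $g\to0$ as $\varrho\to\infty$. The difference $\mathcal G-cg$ solves a linear elliptic equation with locally bounded drift and no zeroth order term. Hence $\mathcal G\ge cg$ on $\{\varrho\geq 1\}$. This gives $\mathcal G(iy)\ge cy^{-2}$ for large $y$, contradicting (5.1). ∎

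### 5.2. From Lemma 5.4 to Proposition 5.3

Assume $\mu\vartheta>\pi$ and fix $1<k_1<k_2<\mu\vartheta/\pi$. A negative power of $\zeta$ gives a coordinate $\xi\in\mathbb H$ on the subsector, with the vertex at infinity. In this coordinate $v=o(|\xi|^{-k_2})$.

For large $T$, the function $(\operatorname{Im}\xi-T)^{k_2}|v|$ attains its maximum over $\{\operatorname{Im}\xi>T\}$ at a point $\xi_T$. The maximum is positive by Corollary 5.2(i). Set
$$
v_T(\xi)=\frac{v\big(\operatorname{Re}\xi_T+iT+(\operatorname{Im}\xi_T-T)\xi\big)}{v(\xi_T)} .
$$
Then $v_T(i)=1$ and $|v_T|\le(\operatorname{Im}\xi)^{-k_2}$. By (3.1), a subsequence converges locally uniformly and in $W^{1,2}_{\rm loc}(\mathbb H)$ to a harmonic function $v_\infty\not\equiv0$.

The map $\iota(\xi)=i(1-i\xi)^{1/k_1}$ embeds $\overline{\mathbb H}$ conformally in a truncated cone $\{\operatorname{Im}\xi\ge c|\xi|,\ |\xi|\ge1\}$. Therefore $\varphi=v_\infty\circ\iota$ satisfies the hypotheses of Lemma 5.4. Caccioppoli's inequality controls the tails in the cone uniformly in $T$. So $e_T=v_T\circ\iota-\varphi$ satisfies
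$$
\int_{\mathbb H}\Big(|\nabla e_T|^2+\frac{e_T^2}{(1+|\xi|)^2}\Big)\to0 .
$$

Choose a bounded $\chi$ which vanishes on the slit, equals $1$ on $\mathbb R$ and satisfies $|\nabla\chi|\le C/(1+|\xi|)$. Transplanted back to $\Sigma'$, the functions $v(\xi_T)(\varphi_p+\chi e_T)$ are twisted competitors on domains which shrink to the origin. For large $T$ they violate Lemma 5.1. ∎

## 6. Proof of Theorem 1.2

Let $X$ be as in Assumption 3.1, and note that $m$ is not an integer. If $m>3$, Proposition 5.3 with $\mu=1$ and some $\vartheta>\pi$ gives a contradiction. So $m=2+a$ with $a=\alpha/\pi$.

Assume that $a>a_0$. The contribution of $\operatorname{Im}\zeta^{j/m}$ to $v$ is
$$
\sin(\pi j/m)\,r^{j/m}\cos\big(j(\theta+\pi)/m\big). \tag{6.1}
$$
For odd $j$ it vanishes on the ray $\theta=\alpha/2$.

We iterate Lemma 3.2. Either $V=O(r^\lambda)$ for every $\lambda<2$, or $V$ has a leading term $v_j\operatorname{Im}\zeta^{j/m}$ with $v_j\ne0$, $j\in\{3,4,5\}$ and $j/m<2$. The cases $j=3,5$ are excluded by (6.1) and Corollary 5.2(ii).

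**Step 1. The case $j=4$.** Take $u\in\mathcal U(1)$ as in Theorem 4.1(i). Choose $T$ so large that $u=\operatorname{Im}Z^4$ for $|Z|\ge T/2$. As $\rho\to0$,
$$
V_\rho:=v_4^{-1}\rho^{-4/m}V(\rho\,\cdot)\longrightarrow\operatorname{Im}\zeta^{4/m}\qquad\text{in } C^1(\{r\le T^m\}).
$$
Let $\chi$ be a cutoff which vanishes on $\mathbb H_{T/2}$ and equals $1$ near $\{|Z|=T\}$. We replace the part of $X$ over $\{r\le\rho T^m\}$ with the disk
$$
\mathbb H_T\ni z\longmapsto\Psi\Big(\rho\,\zeta_1(z),\ v_4\rho^{4/m}\big[u+\chi\,(V_\rho(Z^m)-\operatorname{Im}Z^4)\big]\Big).
$$

The old and the new piece have the same boundary. Their horizontal projections have nonnegative Jacobian, and hence the same area counted with multiplicity.

For the new piece we use $\mathcal A(\xi)\le1+|\xi|^2/2$. For the old piece, whose slope tends to $0$, we use $\mathcal A(\xi)\ge1+(1-o(1))|\xi|^2/2$. The term $\beta$ is negligible because $4/m<2$. So the area changes by at most
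$$
\tfrac12v_4^2\rho^{8/m}\big(\mathcal E(u)+o(1)\big)<0 .
$$
This contradicts minimality.

**Step 2. The remaining case.** Now $V=O(r^\lambda)$ for every $\lambda<2$. Since $6/m<3$, Lemma 3.2 gives
$$
V=V_0+v_5\operatorname{Im}\zeta^{5/m}+O(r^\nu)\qquad\text{for every }\nu\in(5/m,6/m).
$$

If $m\ne5/2$, then $V_0$ does not contribute to $v$. If $m=5/2$, the second term does not contribute, and $V_0$ contributes a multiple of $r^2\cos2\theta$. In both cases $v=v_*+O(r^\nu)$, where $v_*$ is harmonic, homogeneous of degree $5/m$, and zero on $\theta=\alpha/2$.

Corollary 5.2(ii) forces $v_*=0$. Proposition 5.3 then gives $6a/m\le1$, that is $a\le2/5$. This contradicts $a>a_0$ and proves the theorem. ∎

## 7. The polygons and first approximation

**Assumption 7.1.** We fix $0<a\le a_0$ and set $\alpha=\pi a$ and $m=2+a$. For $n\geq2$ we let $\varepsilon=1/n$. The closed polygon $\Gamma_n$ has as consecutive vertices the origin and the points
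$$
(z^m,\ \varepsilon\operatorname{Im}z^4),\qquad z=e^{ik\pi/(4n)},\quad k=0,\dots,4n .
$$

The angle of $\Gamma_n$ at the origin is $\alpha$. Two of its points with the same projection have polar angles $\theta\in[0,\alpha]$ and $\theta+2\pi$. Since $\alpha<m\pi/4$, the first has height $\ge0$, the second has height $\le0$, and the two heights do not both vanish. So $\Gamma_n$ is simple. For the same reason $(z^m,\operatorname{Im}z^4)$ is injective on $\partial S$.

The projection of $\Gamma_n$ bounds a union $\Omega_n$ of $4n$ triangles in the Riemann surface of the logarithm.

**Definition 7.2.** Let $X_n=(w_n,\varepsilon u_n):S\to\mathbb R^3$ be conformal harmonic disks spanning $\Gamma_n$. Assume that they send $0$, $1$ and $-1$ to the origin and to the vertices $k=0$ and $k=4n$. The sequence is ***almost minimizing*** if
$$
\operatorname{Area}(X_n)\le|\Omega_n|+\varepsilon^2(\pi+o(1)).
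$$

Any sequence of least-area disks, so normalized, is almost minimizing. To see this, compare with the graph over $\Omega_n$ which is homogeneous of degree $4/m$ and has boundary $\Gamma_n$. Its Dirichlet integral is $\varepsilon^2(2\pi+o(1))$.

A second example is the following. Take a least-area disk for the polygon formed by the origin and the vertices $k=0,\dots,n$. Parametrize it on the sector $\{0\le\arg z\le\pi/4\}\subset S$, with the three corners corresponding. Reflect it three times across its radial edges. This gives a minimal disk $X_n^*$ spanning $\Gamma_n$. The same comparison, made on each quarter, shows that $(X_n^*)$ is almost minimizing.

Theorem 1.3 is a consequence of the next statement, which we prove in Section 8.

**Theorem 7.3.** *For large $n$, the disk $X_n^*$ is injective, has total angle $m\pi$ at the origin, and is the only least-area disk spanning $\Gamma_n$.*

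### 7.1. Convergence to the model

**Proposition 7.4.** *If $(X_n)$ is almost minimizing, then $(w_n,u_n)\to(z^m,\operatorname{Im}z^4)$ uniformly on $S$.*

*Proof.* The Jacobian of $w_n$ has integral $|\Omega_n|$. By conformality,
$$
\operatorname{Area}(X_n)=|\Omega_n|+2\int|\partial_{\bar z}w_n|^2+\frac{\varepsilon^2}{2}\int|\nabla u_n|^2 .
$$
So the harmonic maps $(w_n,u_n)$ have bounded energy. Their boundary curves converge uniformly to a Jordan curve, and they satisfy a three-point condition. By the Courant–Lebesgue lemma, every subsequence has a further subsequence converging uniformly to some $(w,u)$.

The map $w$ is holomorphic and $\int|\nabla u|^2\le2\pi$. On $\partial S$ we have $(w,u)=(\tau^m,\operatorname{Im}\tau^4)$ with $\tau$ as in Lemma 4.4.

Apply that lemma to $w$ and extend $u$ by $\operatorname{Im}Z^4$. We get an element of some $\mathcal U(z_0)$ with $\mathcal E\le0$. By Theorem 4.1(ii), $z_0=0$ and $u=\operatorname{Im}z^4$ in the new coordinate. The change of coordinate is a conformal automorphism of $S$ fixing three boundary points, so it is the identity. ∎

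### 7.2. Holomorphic data

Repeated reflection across the two edges at the origin extends $X_n$ to the universal cover of $\{0<|z|\le1\}$. Write
$$
w_n=F_n+\overline{G_n},\qquad u_n=\operatorname{Im}h_n,
$$
with $F_n,G_n,h_n$ holomorphic and vanishing at the vertex.

By the reflection symmetries, the functions
$$
f_n=z^{1-a}F_n',\qquad g_n=z^aG_n',\qquad h_n
$$
are single-valued on the punctured disk and real on the real axis. Since the energy is finite, they are holomorphic at $0$. Conformality reads
$$
4F_n'G_n'=\varepsilon^2h_n'^2. \tag{7.1}
$$
By Proposition 7.4 and the maximum principle,
$$
f_n\to mz^2,\qquad g_n\to0,\qquad h_n\to z^4\qquad\text{locally uniformly in }\{|z|<1\}. \tag{7.2}
$$

On $(0,1)$ we have $F_n'+G_n'\ge0$, and $F_n'G_n'\ge0$ by (7.1). So $F_n$ is increasing there. In the same way, it maps $(-1,0)$ monotonically into the ray $e^{i\alpha}\mathbb R_+$.

For $X_n^*$ the additional symmetries give $F_n^*(iz)=i^mF_n^*(z)$ and $h_n^*(iz)=h_n^*(z)$. Thus $z^{-m}F_n^*$ is a function of $z^4$ with at most a double pole at $0$, and hence it is holomorphic. By (7.2), $Z=(F_n^*)^{1/m}$ is a holomorphic coordinate on $\{|z|<0.9\}$ for large $n$, and it converges to $z$. In this coordinate
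$$
h_n^*=\sum_{k\in\{4,8,12,\dots\}}\gamma_k^*Z^k,\qquad \gamma_4^*\to1,\qquad|\gamma_k^*|\le C2^k . \tag{7.3}
$$
By (7.1), $(G_n^*)'=O(\varepsilon^2|z|^{7-m})$, which is much smaller than $(F_n^*)'$. In particular $X_n^*$ has total angle $m\pi$ at the origin.

### 7.3. Graphicality up to the outer boundary

**Lemma 7.5.** *Let $(X_n)$ be almost minimizing. For large $n$, the map $X_n$ is an immersion on $\{1/8\le|z|<1\}$, and its tangent planes there converge uniformly to the horizontal plane.*

*Proof.* On compact subsets this follows from (7.2). If the lemma fails, then along a subsequence there are points $z_n\to z_\infty$, with $|z_\infty|=1$, and affine functions
$$
\ell_n(w,t)=\operatorname{Re}(e^{-i\theta_n}w)+k_nt+l_n,\qquad |k_n|\le C,
$$
such that $\ell_n\circ X_n$ vanishes with its gradient at $z_n$. We may assume that $\ell_n\circ X_n\to\ell(z^m)$, where $\ell$ is a nonconstant affine function vanishing at $z_\infty^m$.

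Let $D$ be the neighbourhood of $z_\infty$ in the universal cover given by $|z|\le1$ and $|z^m-z_\infty^m|\le\rho$, with $\rho$ small. Its boundary consists of an outer arc, on $|z|=1$, and an inner arc.

Along the outer arc, $X_n$ runs monotonically through a polygon inscribed in the curve $(e^{it},\varepsilon\sin(4t/m))$. On this curve $\ell_n$ differs from $\cos(t-\theta_n)+l_n$ by $O(\varepsilon)$ in $C^2$. For large $n$ there are two cases.

- If the line $\{\ell=0\}$ is tangent to the unit circle, then $\ell_n\circ X_n$ has no zero on the inner arc. It changes sign at most twice on the outer arc.
- If the line is transversal, then $\ell_n\circ X_n$ is monotone on the outer arc. It has exactly one zero on the inner arc, because the limit has only one zero there, which is simple and is not an endpoint.

Both cases contradict Radó's lemma. ∎

The map $Y=w_n^{1/m}$ is single-valued on $\{1/8\le|z|\le1\}$. It is a local diffeomorphism inside and is injective on each boundary circle. By degree theory it is a homeomorphism onto an annulus. The outer boundary of this annulus depends only on $\Gamma_n$ and converges to the unit circle.

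So this part of $X_n$ is the graph of a solution $U_n$ of the minimal surface equation, with $\nabla U_n\to0$ uniformly. We denote by $U_n^*$ the corresponding function for $X_n^*$.

For $X_n^*$, the map $w_n^*$ is a local diffeomorphism on $\{0<|z|\le1/8\}$ as well. Hence $X_n^*$ is a graph over all of $\Omega_n$. By the maximum principle its height is positive on the first quarter and negative on the last, away from their radial edges. The argument which showed that $\Gamma_n$ is simple now shows that $X_n^*$ is injective.

## 8. Blow-up analysis and conclusion

Let $X_n$ be any least-area disks spanning $\Gamma_n$, normalized as in Definition 7.2. To prove Theorem 7.3 it remains to show that $X_n=X_n^*$ for large $n$. We drop the index $n$.

**Step 1. Normal form.** Apply Lemma 4.4, after rescaling, to $F$ on the half-disk cut off by the curve $|F|=(3/4)^m$. We obtain a new coordinate, again called $z$, in which $F=\zeta_{z_0}$. It extends to the doubled region by reflection.

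By (7.2) the critical value $\zeta_{z_0}(z_0)$ tends to $0$. So $r:=|z_0|\to0$ by (4.1).

The point $z_0$ is real. Otherwise it would be an interior simple zero of $F'$. Then (7.1) would force $h'(z_0)=G'(z_0)=0$, contradicting fact (b). Equation (7.1) also shows that
$$
h'(z_0)=0\qquad\text{if }z_0\ne0. \tag{8.1}
$$

On $\{1/5\le|Z|\le3/4\}$ we regard $h,G$ as functions of $Z=F^{1/m}$, and $h^*,G^*$ as functions of $Z=(F^*)^{1/m}$. Write $h=\sum_{k\in\mathbb Z}\gamma_kZ^k$, with real coefficients, and set
$$
d^+=\sum_{k\ge1}(\gamma_k-\gamma_k^*)Z^k,\qquad d^-=\sum_{k\le-1}\gamma_kZ^k,\qquad d=d^++d^- .
$$
Define
$$
\delta=\|d^+\|_{L^2(|Z|=1/2)},\qquad\sigma=\delta+r^5 .
$$
Note that $|\gamma_k-\gamma_k^*|\le C2^k\delta$ for $k\ge1$. We claim that $\sigma=0$ for large $n$. Assume instead that $\sigma>0$ along a subsequence.

**Step 2. Estimates at the inner scale.** Let $P_k(z)$ be the polynomial part of $Z^k$, that is, the $k$-th Faber polynomial. Since $h$ is holomorphic in $z$, Cauchy's formula gives
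$$
h=\gamma_0+\sum_{k\ge1}\gamma_kP_k,\qquad\text{and hence}\qquad d^-=\sum_{k\ge1}\gamma_k(P_k-Z^k).
$$
Cauchy's formula on a circle of radius comparable to $r$ gives
$$
|P_k-Z^k|\le(Cr)^{k+1}\ \text{ for }|Z|\ge\tfrac15,\qquad |P_k'(z_0)|\le C^kr^{k-1}.
$$
Moreover $P_1'\equiv1$.

From now on $P'(1)$ and $c_5$ denote the numbers of Lemma 4.3. By scaling and (7.3),
$$
d^-=-\gamma_4^*\,c_5\,z_0^5\,Z^{-1}+O(r^6+r^2\delta), \tag{8.2}
$$
$$
h'(z_0)=\gamma_4^*\,P'(1)\,z_0^3+\gamma_1+O(r\delta+r^7). \tag{8.3}
$$

**Step 3. Comparison of the two graphs.** Put $\psi=(U-U^*)/\varepsilon$, regarded as a function of $Y=w^{1/m}$. By Section 7.3 and conformal invariance, it solves
$$
\operatorname{div}(A_n\nabla\psi)=0,\qquad A_n\to\mathrm{Id}\ \text{ uniformly}, \tag{8.4}
$$
and it vanishes on the outer boundary.

Let $Y(Z)=(Z^m+\overline{G(Z)})^{1/m}$, which converges to $Z$. On the annulus $\{1/4\le|Z|\le1/2\}$ we have
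$$
U(Z^m+\overline G)=\varepsilon\operatorname{Im}h,\qquad U^*(Z^m+\overline{G^*})=\varepsilon\operatorname{Im}h^*,\qquad |\nabla U^*|\le C\varepsilon .
$$
Hence $|\psi(Y(Z))-\operatorname{Im}d(Z)|\le C|G-G^*|(Z)$.

By (7.1), with derivatives now taken in $Z$,
$$
(G-G^*)'=\frac{\varepsilon^2}{4m}\,Z^{1-m}\,(h+h^*)'\,d' .
$$
After one turn around the origin, $G-G^*$ is multiplied by $e^{-2\pi ia}\ne1$. It is therefore determined by the integral of its derivative over one turn. Integrating by parts, we obtain
$$
|\psi(Y(Z))-\operatorname{Im}d(Z)|\le C\varepsilon^2\Big(|d(Z)|+\|d\|_{L^2(\partial B_{|Z|})}\Big). \tag{8.5}
$$

**Step 4. The limit.** Pass to a subsequence such that $z_0^5/\sigma\to t\in[-1,1]$ and $d^+/\sigma\to d_\infty$ locally uniformly in $\{|Z|<1/2\}$. By (8.2) and (8.5),
$$
\psi(Y(Z))/\sigma\longrightarrow\operatorname{Im}\big(d_\infty-tc_5Z^{-1}\big)
$$
locally uniformly in $\{1/4\le|Z|<1/2\}$.

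By the maximum principle, $\psi/\sigma$ is bounded outside the curve $Y(\{|Z|=1/4\})$. Equation (8.4) gives interior Hölder estimates, and Caccioppoli's inequality holds up to the outer boundary. So a subsequence of $\psi/\sigma$ converges locally uniformly in $\{1/4<|Z|<1\}$ to a harmonic function vanishing on the unit circle. Comparing Fourier coefficients gives
$$
d_\infty=-tc_5Z .
$$

The convergence of $\psi(Y(Z))/\sigma$ is uniform on $\{|Z|=1/2\}$. By (8.2) and (8.5), $\operatorname{Im}d^+/\sigma$ converges in $L^2$ of that circle. Since $d^+$ has only positive frequencies, $d^+/\sigma\to d_\infty$ in $L^2$ of the circle as well.

If $t=0$, both $\delta/\sigma$ and $r^5/\sigma$ would tend to $0$, although their sum is $1$. Therefore $t\ne0$. For large $n$ this means
$$
z_0\neq0,\qquad\delta=O(r^5),\qquad\gamma_1=-c_5z_0^5+o(r^5).
$$
Inserting this in (8.1) and (8.3), we get
$$
0=\gamma_4^*\,P'(1)\,z_0^3-c_5z_0^5+o(r^5).
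$$
Dividing by $z_0^3$ gives $P'(1)=0$. Dividing next by $z_0^5$ gives $c_5=0$. This contradicts Lemma 4.3.

**Step 5. Conclusion.** For large $n$ we therefore have $\sigma=0$. So $z_0=0$ and $h=h^*$, and $G=G^*$ by (7.1). By (8.5) and the maximum principle, $U=U^*$ on the outer annulus as well.

Thus $X_n$ and $X_n^*$ are conformal parametrizations of the same graph with the same three-point normalization, and they coincide. This proves Theorem 7.3, and with it Theorem 1.3. ∎
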